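\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Least energy and concentration sets for a supercritical equation]{The least energy and the concentration set of solutions to a singularly perturbed supercritical elliptic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary nontrivial solutions, of any sign, to
\[
-\eps^{2}\Delta_{g}u+u=|u|^{p-2}u
\]
on a compact $n$-dimensional Riemannian manifold, with Neumann condition if there is a boundary. For supercritical $p$, let $k$ be the smallest integer with $k\geq n-\frac{2p}{p-2}$. We prove that every solution has energy at least $c\,\eps^{n-k}$, and that every sequence of solutions concentrates, as $\eps\to0$, on a set of $k$-dimensional measure at least $c$. Between consecutive higher critical exponents, the known solutions concentrating at submanifolds show that this is optimal.

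On a closed manifold, solutions with energy of order $\eps^{n-k}$ concentrate on a $k$-rectifiable set which is in equilibrium under a uniformly elliptic tension. This set carries a stationary varifold if $k=1$. For $k\geq2$ we construct positive solutions which concentrate at a smooth submanifold that is not minimal.
\end{abstract}
\maketitle

\section{Introduction}

Throughout this paper $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\geq3$, with or without boundary. Given $p>2$ and $\eps\in(0,1]$, we look at all the solutions of
\[
(\wp_{\eps})\qquad\left\{
\begin{array}{l}
-\eps^{2}\Delta_{g}u+u=|u|^{p-2}u\ \text{ in }M,\qquad \partial_\nu u=0\ \text{ on }\partial M,\\
u\in\mathcal{C}^{2}(M),\quad u\not\equiv0.
\end{array}\right.
\]
No sign, symmetry or bound is imposed. By the \emph{energy} of a solution we mean
\[
\int_M|u|^p\,dv_g=\int_Me_\eps(u)\,dv_g,\qquad e_\eps(u):=\eps^2|\nabla_gu|^2+u^2 .
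\]
We write $2_m^*:=\frac{2m}{m-2}$ for $m\geq3$, and $2^*_1=2_2^*:=\infty$.

If $p<2_n^*$, the least energy is of order $\eps^n$ and it is attained by solutions with a single peak. The peak was located by Ni and Takagi \cite{nt} in Euclidean domains and by Byeon and Park \cite{bp} on manifolds.

For supercritical $p$ the theory has consisted mainly of constructions. Clapp, Ghimenti and Micheletti \cite{cgm} obtained solutions concentrating at a $k$-dimensional fiber of a warped product or of a harmonic morphism. Without symmetry, solutions concentrating at a nondegenerate minimal submanifold of dimension $k$ along a sequence $\eps_j\to0$ were found by Mahmoudi and Malchiodi \cite{mm} for the Neumann problem, and by Mahmoudi, Subiabre S\'anchez and Yao \cite{msy} on closed manifolds; see also \cite{dkw}. These works go back to conjectures of Ni \cite{ni} and of Ambrosetti, Malchiodi and Ni \cite{amn}. They all need $p<2^*_{n-k}$, and they all start from a prescribed profile.

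Our interest is in the converse questions. What is the least energy when $p$ is supercritical? Is concentration at a set of positive dimension unavoidable, and which dimension? Must that set be minimal? The answers depend on the numbers
\[
N_p:=\frac{2p}{p-2},\qquad\theta:=n-N_p,\qquad k:=\min\{j\in\mathbb{Z}:j\geq\theta\}.
\]
For $p>2_n^*$, this $k$ is the unique integer in $\{1,\dots,n-2\}$ such that
\[
2^*_{n-k+1}<p\leq2^*_{n-k}.
\]

\subsection{The least energy}

The monotonicity formula of Pacard \cite{pac} leads to the lower bound $c\,\eps^{n-\theta}$ for the energy. This is the exponent suggested by scaling, and we know of no better bound in the literature. Our main result says that $\theta$ may always be rounded up to an integer.

\begin{theorem}\label{thm:energy}
Let $p>2_n^*$. There is $c=c(M,g,p)>0$ such that, for every $\eps\in(0,1]$, every solution of $(\wp_\eps)$ satisfies
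\[
\int_M|u|^p\,dv_g\geq c\,\eps^{n-k}.
\]
More precisely, for each $\delta>0$ there is $c_\delta>0$ such that
\begin{equation}\label{eq:density}
\int_{B_g(x,r)}e_\eps(u)\,dv_g\geq c_\delta\,\eps^{n-k}r^k\qquad\text{whenever }|u(x)|\geq\delta\text{ and }\eps\leq r\leq1 .
\end{equation}
\end{theorem}

Let $\mathfrak{m}(\eps)$ be the infimum of the energies of the solutions of $(\wp_\eps)$. The theorem identifies its order of magnitude in the settings of \cite{cgm,mm,msy}. In particular, the solutions of \cite{mm,msy} have the least possible order of energy when their dimension is $k$.

\begin{corollary}\label{cor:sharp}
Let $2^*_{n-k+1}<p<2^*_{n-k}$.
\begin{enumerate}
\item[(a)] If $M$ is a warped product $M_0\times_{f^2}F$ of closed manifolds with $\dim F=k$, then $c\,\eps^{n-k}\leq\mathfrak{m}(\eps)\leq C\eps^{n-k}$ for every $\eps\in(0,1]$.
\item[(b)] If $M$ is closed and contains a compact embedded nondegenerate minimal submanifold of dimension $k$, or if $M$ is the closure of a smooth bounded domain in $\R^n$ and $\partial M$ contains such a submanifold, then
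\[
0<\liminf_{\eps\to0}\eps^{k-n}\mathfrak{m}(\eps)<\infty .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds are Theorem \ref{thm:energy}.

(a): For functions on $M_0$ the equation is $-\eps^2\dv(f^k\nabla u)+f^ku=f^k|u|^{p-2}u$, which is subcritical. A minimizer of the associated Sobolev quotient gives a solution. Testing the quotient with a bump of width $\eps$ bounds the energy of this solution by $C\eps^{n-k}$.

(b): If $K$ is the submanifold, \cite[Theorem 1.1]{msy} and \cite[Theorem 1.1]{mm} provide $\eps_j\to0$ and solutions with $0<u_j\leq C\exp(-d_g(\cdot,K)/C\eps_j)$. Their energy is at most $C\eps_j^{n-k}$.
\end{proof}

We also obtain a Liouville theorem. For $p<2^*_{n-k}$, the ground state of $\R^{n-k}$, regarded as a function on $\R^n$, shows that the power $R^k$ is optimal.

\begin{corollary}\label{cor:liouville}
Let $p>2_n^*$. Every nontrivial $\mathcal{C}^2$-solution of $-\Delta u+u=|u|^{p-2}u$ in $\R^n$ satisfies
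\[
\liminf_{R\to\infty}R^{-k}\int_{|x|<R}(|\nabla u|^2+u^2)\geq c(n,p)>0 .
\]
\end{corollary}

\subsection{The concentration set}

Let $\eps_j\to0$ and let $u_j$ solve $(\wp_{\eps_j})$. The \emph{concentration set} $\Sigma$ of $(u_j)$ consists of the points of $M$ which have no neighborhood where $u_j\to0$ uniformly. It is compact. The next result makes no assumption on the energy.

\begin{theorem}\label{thm:dim}
Let $p>2_n^*$. There is $c=c(M,g,p)>0$ such that every concentration set satisfies $\HH^k(\Sigma)\geq c$.
\end{theorem}

So, if $p>2^*_{n-j}$, no sequence of solutions concentrates on a set with $\HH^{j+1}(\Sigma)=0$, whatever the profile of the solutions and however irregular the set. For a smooth $j$-dimensional submanifold this can be seen with a Pohozaev identity, as in Passaseo's work \cite{pas}. Ni \cite{ni} conjectured that $j$-dimensional concentration occurs when $p$ is below a threshold depending on $j$. Theorem \ref{thm:dim} shows that this threshold never exceeds $2^*_{n-j}$.

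For solutions with the least order of energy we can describe $\Sigma$. Their normalized energy densities have a weakly convergent subsequence, to which the following theorem applies.

\begin{theorem}\label{thm:structure}
Let $\partial M=\emptyset$ and $p>2_n^*$. Assume that $\eps_j\to0$, that $u_j$ solves $(\wp_{\eps_j})$, and that $\eps_j^{k-n}|u_j|^pdv_g$ converges weakly to a finite measure $\mu$.
\begin{enumerate}
\item[(a)] $\Sigma=\spt\mu$ is $k$-rectifiable, $0<\HH^k(\Sigma)<\infty$, and $\mu=\rho\,\HH^k|_\Sigma$ with $\rho\geq c(M,g,p)>0$.
\item[(b)] There is a measurable field $B$ of symmetric nonnegative endomorphisms of $T_x\Sigma$, with $\tr B\leq k-\theta<1$, such that
\begin{equation}\label{eq:equil}
\int_\Sigma\sum_{i=1}^k\langle\nabla_{e_i}X,\,e_i-Be_i\rangle\,d\mu=0
\end{equation}
for every $\mathcal{C}^1$ vector field $X$ on $M$. Here $(e_i)$ is an orthonormal basis of $T_x\Sigma$.
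\end{enumerate}
\end{theorem}

\subsection{Minimality}

If $k=1$, then \eqref{eq:equil} says that $(1-\tr B)\mu$ is the weight of a stationary rectifiable varifold. If $p=2^*_{n-k}$, then $B=0$ and the same is true of $\mu$. In general, wherever $\Sigma$ is a $\mathcal{C}^2$-submanifold, normal fields in \eqref{eq:equil} give $\tr\mathrm{II}=\sum_i\mathrm{II}(e_i,Be_i)$ a.e. Hence
\[
|\tr\mathrm{II}|\leq(k-\theta)\max_{|v|=1}|\mathrm{II}(v,v)| .
\]

The energy heuristics of \cite{amn}, and the analogy with the Allen--Cahn equation \cite{ht}, suggest that $\Sigma$ should always be minimal. In all the remaining cases this is false, even for positive solutions.

\begin{theorem}\label{thm:example}
Let $k\geq2$ and $2^*_{n-k+1}<p<2^*_{n-k}$. There are a smooth metric on the $n$-torus, a sequence $\eps_j\to0$ and positive solutions of $(\wp_{\eps_j})$, with energy at most $C\eps_j^{n-k}$, whose concentration set is a smooth embedded $k$-torus with nowhere vanishing mean curvature.
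\end{theorem}

The profile of these solutions oscillates along the torus, like the periodic solutions discovered by Dancer \cite{d}. For complex-valued solutions on curves, an oscillating phase was already known to modify the equilibrium condition \cite{mmm}.

\subsection{The method}

Up to a term which is negligible at scales much larger than $\eps$, the stress tensor of a solution is a positive multiple of $I-Q$, with $Q\geq0$ and $\tr Q\leq N_p$. Such tensors are familiar from the generalized varifolds of Ambrosio and Soner \cite{as}. The monotonicity formula uses the trace of $I-Q$, which is at least $\theta$. We use its rank, which is at least $k$. Integrality of the dimension was exploited in a different way, for the Lane--Emden equation, by Wang and Wei \cite{ww}.

The qualitative consequences of a rank bound are due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{adhr}. We need a quantitative one, of Michael--Simon type (Proposition \ref{prop:ms}). Estimates of this kind were obtained recently by De Philippis, Gennaioli, Pigati and Rindler \cite{dgpr}, following \cite{dp,ft}, and we claim no novelty for that proposition. We include a complete proof of the version we use.

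We do not treat $p=2_n^*$. Nor do we show that the bound in Theorem \ref{thm:energy} is attained on every manifold, or when $p=2^*_{n-k}$.

Section \ref{sec:local} introduces the local problem and its stress tensor. In Section \ref{sec:outline} we derive Theorems \ref{thm:energy} and \ref{thm:dim} and Corollary \ref{cor:liouville} from two estimates, which are established in Sections \ref{sec:small} and \ref{sec:decay}. Theorem \ref{thm:structure} is proved in Section \ref{sec:limit}, Theorem \ref{thm:example} in Section \ref{sec:example}, and Proposition \ref{prop:ms} in Appendix \ref{sec:app}.

\section{The local problem}\label{sec:local}

Fix $p>2_n^*$ and set $\alpha:=\frac2{p-2}$, so that $N_p=2\alpha+2=\alpha p$. Write $B_r:=B(0,r)\subset\R^n$.

If $\partial M\neq\emptyset$ we replace $M$ by its double and extend $u$ evenly. In boundary normal coordinates the doubled metric is Lipschitz and $u$ remains of class $\mathcal{C}^2$. By compactness there are $\Lambda\geq1$ and, for each $x\in M$, a chart $\varphi_x:B_1\to M$ with $\varphi_x(0)=x$ such that
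\[
\Lambda^{-1}|y-y'|\leq d_g(\varphi_x(y),\varphi_x(y'))\leq|y-y'|,\qquad B_g(x,r/\Lambda)\subset\varphi_x(B_r)\quad(r\leq1),
\]
and in which the equation reads
\begin{equation}\label{eq:local}
-\eps^2\dv(A\nabla u)+au=b|u|^{p-2}u\qquad\text{in }B_1 .
\end{equation}
Here $A$ is a symmetric matrix with $A(0)=I$, the coefficients $A,a,b$ are $\Lambda$-Lipschitz, and $\Lambda^{-1}\leq A,a,b\leq\Lambda$. In Sections \ref{sec:local} to \ref{sec:decay}, constants in statements about \eqref{eq:local} depend only on $n,p,\Lambda$ and on the parameters indicated.

Only this local form will be used for Theorems \ref{thm:energy} and \ref{thm:dim}. They hold therefore also for $-\eps^2\dv_g(c\nabla_gu)+au=b|u|^{p-2}u$ with positive Lipschitz coefficients. This covers the reduced equation of \cite{cgm} and the Schr\"odinger equation with a potential.

For a solution of \eqref{eq:local} we define
\begin{gather*}
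e:=\eps^2A\nabla u\cdot\nabla u+au^2,\qquad m(r):=\int_{B_r}e,\qquad Z:=\eps^2uA\nabla u,\\
T:=\Big(\frac e2-\frac bp|u|^p\Big)I-\eps^2\nabla u\otimes A\nabla u,\qquad
\sigma:=I-N_p\frac{\eps^2\nabla u\otimes\nabla u}{\eps^2|\nabla u|^2+au^2},
\end{gather*}
with $\sigma:=I$ where $e=0$. The divergence of a matrix is taken row by row. Note that $\sigma$ takes values in the compact convex set
\[
\mathcal{K}_p:=\{I-Q:\ Q=Q^{t}\geq0,\ \tr Q\leq N_p\}.
\]

\begin{lemma}\label{lem:stress}
The following statements hold, and \emph{(a)} and \emph{(b)} do not require $A(0)=I$.
\begin{enumerate}
\item[(a)] $\dv Z=e-b|u|^p$ and $|Z|\leq C\eps e$. Moreover, $\int_{B_{3r}}|u|^p\leq Cm(4r)$ if $\eps\leq4r\leq1$.
\item[(b)] $|T|+|\dv T|\leq C(e+|u|^p)$.
\item[(c)] $|N_pT-e\sigma-\alpha(\dv Z)I|\leq C|x|e$.
\item[(d)] Every matrix in $\mathcal{K}_p$ has rank at least $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
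(a): Multiply \eqref{eq:local} by $u$. The last assertion follows by testing the resulting identity with a cut-off function.

(b): By \eqref{eq:local}, $(\dv T)_i=\frac{\eps^2}2\partial_iA\,\nabla u\cdot\nabla u+\frac12\partial_ia\,u^2-\frac1p\partial_ib\,|u|^p$.

(c): By (a), $\frac e2-\frac bp|u|^p=\frac e{N_p}+\frac1p\dv Z$. Now use $|A(x)-I|\leq C|x|$.

(d): We have $\dim\ker(I-Q)\leq\tr Q\leq N_p<n-k+1$.
\end{proof}

We denote by $\|\cdot\|$ the total mass of a measure, and by
\[
\HH^k_\infty(E):=\inf\Big\{\sum_i\rho_i^k:\ E\subset\bigcup_iB(z_i,\rho_i)\Big\}
\]
the Hausdorff content of a set $E$.

\begin{proposition}\label{prop:ms}
Let $\mathcal{K}$ be a compact convex set of $n\times n$ matrices of rank at least $k\geq1$. There is $C=C(\mathcal{K})$ with the following property. If $\mu$ is a finite positive measure concentrated on a Borel set $E\subset\R^n$, $\sigma:\R^n\to\mathcal{K}$ is a Borel map, and $S$ is a finite matrix-valued measure whose divergence is a finite measure, then
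\[
\|\mu\|\leq C\big(\HH^k_\infty(E)^{1/k}\,\|\dv S\|+\|S-\sigma\mu\|\big).
\]
\end{proposition}

\begin{proof}
See Appendix \ref{sec:app}.
\end{proof}

\section{Outline of the proof of Theorems \ref{thm:energy} and \ref{thm:dim}}\label{sec:outline}

We need one estimate below the scale $\eps$ and one above it. In both, $u$ is a solution of \eqref{eq:local}.

\begin{proposition}\label{prop:small}
For each $\delta>0$ there is $c_\delta>0$ such that, if $B(y,\eps)\subset B_1$ and $|u(y)|\geq\delta$, then $\int_{B(y,\eps)}e\geq c_\delta\eps^n$.
\end{proposition}

\begin{proof}
See Section \ref{sec:small}.
\end{proof}

\begin{proposition}\label{prop:decay}
There is $C_*$ such that, for each $\eta\in(0,1)$, one can find $\delta,r_0\in(0,\frac14)$ and $R\geq1$ with the following property. If $4R\eps\leq r\leq r_0$ and
\[
E:=\{x\in B_{2r}:\ |u|>\delta\text{ at some point of }B(x,R\eps)\},
\]
then
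\[
m(r)\leq\Big(\eta+C_*\frac{\HH^k_\infty(E)^{1/k}}r\Big)\,m(4r).
\]
\end{proposition}

\begin{proof}
See Section \ref{sec:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Since $\int u^2\leq\int|u|^p$, we have $\max|u|\geq1$. So it is enough to prove \eqref{eq:density}. This follows from the local statement
\begin{equation}\label{eq:localdensity}
|u(0)|\geq\delta'\quad\Longrightarrow\quad\Theta(r):=\eps^{k-n}r^{-k}m(r)\geq c(\delta')>0\quad\text{for }\eps\leq r\leq1 .
\end{equation}

Take $\eta:=\frac12 4^{-k}$ in Proposition \ref{prop:decay} and let $4R\eps\leq r\leq r_0$. Choose a maximal $2\eps$-separated subset $\{y_i\}$ of $\{|u|>\delta\}\cap B_{9r/4}$. The balls $B(y_i,\eps)$ are disjoint and lie in $B_{4r}$. By Proposition \ref{prop:small} there are at most $C\eps^{-n}m(4r)$ of them. The balls $B(y_i,(R+2)\eps)$ cover $E$, so $\HH^k_\infty(E)\leq C\eps^{k-n}m(4r)$. Proposition \ref{prop:decay} now gives
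\[
\Theta(r)\leq\big(\tfrac12+C\,\Theta(4r)^{1/k}\big)\,\Theta(4r).
\]
Hence there is $c_1>0$ such that $\Theta(4r)\leq c_1$ implies $\Theta(r)\leq\Theta(4r)$.

Let $\eps\leq r\leq r_0$ and suppose that $\Theta(r)\leq c_1$. Divide $r$ by $4$ as long as $r\geq16R\eps$. We reach $r'\in[\eps,16R\eps)$ with
\[
\Theta(r)\geq\Theta(r')\geq(16R)^{-k}\eps^{-n}m(\eps)\geq(16R)^{-k}c_{\delta'},
\]
by Proposition \ref{prop:small}. This proves \eqref{eq:localdensity} for $r\leq r_0$. For $r>r_0$ we use $m(r)\geq m(r_0)$ if $\eps\leq r_0$, and $m(r)\geq m(\eps)\geq c_{\delta'}\eps^n$ if $\eps>r_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
If $|u|\leq\frac12$ everywhere, then $\Delta(u^2)\geq cu^2$. Comparing $u^2$ with $\rho^{-2}(|x-y|^2+C)$ in $B(y,\rho)$ and letting $\rho\to\infty$, we get $u\equiv0$. So $|u(y)|>\frac12$ for some $y$. Apply \eqref{eq:localdensity} to $u(y+Rx)$, with $\eps=1/R$ and $r=1$.
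\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
For $r\leq\frac14$ let $\{x_i\}$ be a maximal $r/\Lambda$-separated subset of $M$. The sets $\varphi_{x_i}(B_r)$ cover $M$, and the overlap of the sets $\varphi_{x_i}(B_{4r})$ is bounded independently of $r$. Summing Proposition \ref{prop:decay} over these charts we obtain, for $4R\eps\leq r\leq r_0$,
\[
\int_Me_\eps(u)\leq C_1\Big(\eta+\frac{C_*}r\max_i\HH^k_\infty(E_i)^{1/k}\Big)\int_Me_\eps(u),
\]
where $E_i$ is the set $E$ of the $i$-th chart and $C_1\geq1$ is independent of $\eta$ and $r$. Fix $\eta:=1/(2C_1)$ and $r:=r_0$. Then $\max_i\HH^k_\infty(E_i)\geq c$. Thus, for small $\eps$, the $R\eps$-neighborhood of $\{|u|>\delta\}$ in $M$ has $k$-dimensional content at least $c'=c'(M,g,p)>0$.

Now cover $\Sigma$ by finitely many open balls of radii $\rho_l$. Their union contains a compact neighborhood of $\Sigma$, outside of which $u_j\to0$ uniformly. For large $j$ the union therefore contains the $R\eps_j$-neighborhood of $\{|u_j|>\delta\}$. So $\sum_l\rho_l^k\geq c'$, and the theorem follows.
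\end{proof}

\section{The small energy estimate}\label{sec:small}

Proposition \ref{prop:small} is a version of the $\eps$-regularity theorem of Pacard \cite{pac}, for Lipschitz coefficients and solutions of any sign. We prove it with a Gaussian monotonicity formula, as in Giga and Kohn \cite{gk}.

\begin{lemma}\label{lem:morrey}
Let $u$ solve \eqref{eq:local} with $\eps=1$ and $b(0)=1$, and set $\mathfrak{e}:=\int_{B_1}(|\nabla u|^2+u^2+|u|^p)$. Then $\sup_{0<r\leq1}r^{-\theta}\int_{B_r}|u|^p\to0$ as $\mathfrak{e}\to0$, uniformly in $u$ and in the coefficients.
\end{lemma}

\begin{proof}
Fix $\zeta\in\mathcal{C}_c^\infty(B_1,[0,1])$ with $\zeta=1$ on $B_{1/2}$. Put $\phi=\phi_r:=\zeta\exp(-|x|^2/2r^2)$ and
\[
D(r):=r^{-\theta}\!\int\phi|\nabla u|^2,\qquad P(r):=r^{-\theta}\!\int\phi|u|^p,\qquad H(r):=r^{-\theta-2}\!\int\phi u^2,
\]
\[
\Phi:=D+P+H,\qquad F:=\tfrac12D-\tfrac1pP+\tfrac\alpha2H .
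\]

\textbf{Step 1}: Almost monotonicity. Let $r\leq\frac12$, and let $\mathcal{E}$ denote any quantity bounded in absolute value by $Cr(\Phi(2r)+\mathfrak{e})$. Write $\ell:=\frac12|\nabla u|^2-\frac1p|u|^p$ and $v:=\alpha u+x\cdot\nabla u$. We have
\[
|T-\ell I+\nabla u\otimes\nabla u|\leq C|x|(|\nabla u|^2+|u|^p)+Cu^2 .
\]
Test $\dv T$ with $\phi x$, using Lemma \ref{lem:stress}(b), and test the identity in Lemma \ref{lem:stress}(a) with $\phi$. We get
\begin{align}
r^{-\theta}\int\phi\Big[\Big(n-\frac{|x|^2}{r^2}\Big)\ell-|\nabla u|^2+\frac{(x\cdot\nabla u)^2}{r^2}\Big]&=\mathcal{E},\label{eq:I}\\
D-P-r^{-\theta-2}\int\phi\,u\,x\cdot\nabla u&=\mathcal{E}.\label{eq:II}
\end{align}
The errors are estimated with $(1+|x|/r)^3\phi_r\leq C\phi_{2r}$ and $|u||\nabla u|\leq r|\nabla u|^2+u^2/r$. The terms containing $\nabla\zeta$ are at most $Cr^{-\theta-2}\exp(-1/8r^2)\,\mathfrak{e}\leq Cr\mathfrak{e}$.

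Since $r\partial_r\phi=\phi|x|^2/r^2$ and $n-\theta-2=2\alpha$, an integration by parts gives
\begin{equation}\label{eq:III}
rH'=2r^{-\theta-2}\int\phi\,uv+\mathcal{E}.
\end{equation}
Since $N_p\ell-|\nabla u|^2=\alpha(|\nabla u|^2-|u|^p)$, formulas \eqref{eq:I} and \eqref{eq:II} give
\[
r\big(\tfrac12D-\tfrac1pP\big)'=r^{-\theta}\int\phi\,\ell\Big(\frac{|x|^2}{r^2}-n+N_p\Big)=r^{-\theta-2}\int\phi\,v\,x\cdot\nabla u+\mathcal{E}.
\]
Combining this with \eqref{eq:II} and \eqref{eq:III} we obtain
\begin{equation}\label{eq:mono}
rF'=r^{-\theta-2}\int\phi v^2+\mathcal{E},\qquad F=\frac{rH'}4+\frac P{N_p}+\mathcal{E}.
\end{equation}

\textbf{Step 2}: Conclusion. Let $\rho\in(0,\frac14)$ and set
\[
\Phi^*:=\sup_{(0,\rho]}\Phi,\qquad t:=\rho^{-\theta-2}\mathfrak{e},\qquad\beta:=\rho\Phi^*+t .
\]
Since $u$ is $\mathcal{C}^1$, $\Phi(r)\to0$ as $r\to0$, so $\Phi^*<\infty$. On $[\rho/2,2\rho]$ we have $\Phi\leq Ct$. Hence $|\mathcal{E}|\leq Cr(\Phi^*+t)$ for $r\leq\rho$, and \eqref{eq:mono} yields
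\begin{equation}\label{eq:Fbound}
F\leq C\beta,\qquad\frac{rH'}4+\frac P{N_p}\leq C\beta\qquad\text{on }(0,\rho].
\end{equation}
At a maximum point of $H$ on $(0,\rho]$ we have $H'\geq0$, so $P\leq C\beta$ there. H\"older's inequality gives $H\leq CP^{2/p}$. Therefore $H\leq C\beta^{2/p}$ on all of $(0,\rho]$.

For $r\leq\rho/2$, integrate the second inequality in \eqref{eq:Fbound} over $[r,2r]$ against $ds/s$. As $P(s)\geq2^{-\theta}P(r)$ on this interval, we get $P(r)\leq C(\beta+\beta^{2/p})$. Finally $D\leq2F+P$. So $\Phi^*\leq C(\beta+\beta^{2/p})$. If $\rho$ is small, Young's inequality allows us to absorb the terms containing $\Phi^*$, and we find
\[
\Phi^*\leq C(\rho^\alpha+t+t^{2/p}).
\]
Now $r^{-\theta}\int_{B_r}|u|^p$ is at most $2\Phi^*$ for $r\leq\rho$, and at most $t$ for $r>\rho$. Let first $\mathfrak{e}\to0$ and then $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
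Rescaling $B(y,\eps)$ to $B_1$, we may take $\eps=1$ and $y=0$. The bounds on the coefficients are preserved, except for the normalization $A(0)=I$.

Suppose that there is a sequence of solutions with $|u(0)|\geq\delta$ and $\int_{B_1}e\to0$. By Lemma \ref{lem:stress}(a), $\int_{B_{3/4}}|u|^p\to0$. Given $x_1\in B_{1/2}$, we make an affine change of variables which maps $B_1$ onto an ellipsoid in $B(x_1,\frac14)$, and we multiply $u$ and the equation by constants. This puts us in the situation of Lemma \ref{lem:morrey}, with a larger $\Lambda$. Thus
\begin{equation}\label{eq:morrey}
\sup_{x_1\in B_{1/2},\ 0<r\leq1/4}\ r^{-\theta}\int_{B(x_1,r)}|u|^p\to0 .
\end{equation}

Let $x_1$ maximize $(\frac12-|x|)^\alpha|u(x)|$ on $B_{1/2}$. Set $K:=|u(x_1)|$ and
\[
\lambda:=\min\big\{\tfrac12(\tfrac12-|x_1|),\,K^{-1/\alpha}\big\}.
\]
Then $\min\{4^{-\alpha}\delta,1\}\leq K\lambda^\alpha\leq1$ and $|u|\leq2^\alpha K$ on $B(x_1,\lambda)$. So $w(x):=u(x_1+\lambda x)/K$ is bounded on $B_1$, and it solves a uniformly elliptic equation with bounded right-hand side. By the interior H\"older estimate, $|w|\geq\frac12$ on a ball of fixed radius. Hence
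\[
\lambda^{-\theta}\int_{B(x_1,\lambda)}|u|^p\geq cK^p\lambda^{N_p}=c(K\lambda^\alpha)^p\geq c\min\{4^{-\alpha}\delta,1\}^p,
\]
which contradicts \eqref{eq:morrey}.
\end{proof}

\section{The decay estimate}\label{sec:decay}

The term $\dv Z$ in Lemma \ref{lem:stress}(c) need not be small pointwise. It becomes small after averaging at the scale $R\eps$.

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Let $\delta,R,r$ be such that $R\geq1$ and $4R\eps\leq r\leq\frac14$, and put $\eta':=\delta^{p-2}+R^{-1}+r$. The constants $C$ below do not depend on $\delta,R,r$.

A bar denotes convolution with a standard mollifier supported in $B_{R\eps}$. Take $\psi\in\mathcal{C}_c^\infty(B_{2r},[0,1])$ with $\psi=1$ on $B_{5r/4}$ and $|\nabla\psi|\leq C/r$. Define
\[
S:=N_p\,\psi\,\overline{T}\,dx,\qquad\mu:=1_E\,\psi\,\overline{e}\,dx,\qquad\hat\sigma:=\overline{e\sigma}\,/\,\overline{e},
\]
with $\hat\sigma:=I$ where $\overline e=0$. By convexity, $\hat\sigma$ takes values in $\mathcal{K}_p$.

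From $|Z|\leq C\eps e$ we get
\begin{equation}\label{eq:Z}
\int_{B_{2r}}|\dv\overline{Z}|\leq\frac C{R\eps}\int_{B_{3r}}|Z|\leq\frac CR\,m(4r).
\end{equation}
If $x\in B_{2r}\setminus E$, then $|u|\leq\delta$ on $B(x,R\eps)$. So Lemma \ref{lem:stress}(a) gives $\overline{e}\leq C\delta^{p-2}\overline{e}+|\dv\overline{Z}|$ at $x$, and therefore
\begin{equation}\label{eq:tail}
\int_{B_{2r}\setminus E}\psi\,\overline{e}\leq C\eta'\,m(4r).
\end{equation}
Since $\int\psi\,\overline{e}\geq m(r)$, it follows that $\|\mu\|\geq m(r)-C\eta'm(4r)$. By Lemma \ref{lem:stress}(c), \eqref{eq:Z} and \eqref{eq:tail},
\[
\|S-\hat\sigma\mu\|\leq C\eta'\,m(4r).
\]
By Lemma \ref{lem:stress}(a) and (b),
\[
\|\dv S\|\leq\frac Cr\int_{B_{3r}}(e+|u|^p)\leq\frac Cr\,m(4r).
\]
Lemma \ref{lem:stress}(d) allows us to apply Proposition \ref{prop:ms} with $\mathcal{K}=\mathcal{K}_p$. We obtain
\[
m(r)\leq C\Big(\eta'+\frac{\HH^k_\infty(E)^{1/k}}r\Big)m(4r).
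\]
It remains to choose $\delta$, $R$ and $r_0$ so that $C\eta'\leq\eta$ for $r\leq r_0$.
\end{proof}

\section{The limit measure}\label{sec:limit}

We use \cite[Theorem 1.3]{adhr}, applied to the operator $(S,f)\mapsto\dv S-f$. It gives the following statement. \emph{Let $\mu$ be a positive measure on an open subset of $\R^n$, and let $\sigma$ be a bounded matrix field of rank at least $k$, $\mu$-a.e. If $\dv(\sigma\mu)$ is a measure bounded by $C\mu$, then $\mu$ vanishes on every Borel set of zero $k$-dimensional integral-geometric measure.}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We divide the proof into three steps.

\textbf{Step 1}: Density bounds. We have $e_\eps(u)-|u|^p=\frac{\eps^2}2\Delta_g(u^2)$, and $\eps_j^{k-n}\int u_j^2$ is bounded. So $\eps_j^{k-n}e_{\eps_j}(u_j)dv_g$ also converges to $\mu$. Near a point outside $\Sigma$ we have $|u_j|^p\leq o(1)e_{\eps_j}(u_j)$, so $\mu$ vanishes there.

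Let $x\in\Sigma$. Suppose that $|u_j|\leq\frac12$ on a small ball $B_g(x,2s)$ for all large $j$. Then $\eps_j^2\Delta_g(u_j^2)\geq cu_j^2$ on this ball. Comparison with $s^{-2}(d_g(\cdot,y)^2+C\eps_j^2)$ gives $|u_j(y)|\leq C\eps_j/s$ for $y\in B_g(x,s)$, which is impossible. Hence, along a subsequence, there are $x_j\to x$ with $|u_j(x_j)|>\frac12$. By \eqref{eq:density},
\[
\mu(B_g(x,r))\geq cr^k\qquad\text{for }x\in\Sigma,\ 0<r\leq1 .
\]
So $\Sigma=\spt\mu$ and $\mu\geq c\,\HH^k|_\Sigma$, see \cite[Theorem 6.9]{mat}. In particular $\HH^k(\Sigma)<\infty$, while $\HH^k(\Sigma)>0$ by Theorem \ref{thm:dim}.

\textbf{Step 2}: Rectifiability. Along a subsequence, $N_p\eps_j^{k-n+2}\nabla_gu_j\otimes\nabla_gu_j\,dv_g$ converges to $Q\mu$, where $Q$ is a field of symmetric nonnegative endomorphisms with $\tr Q\leq N_p$. The tensor
\[
\big(\tfrac12e_{\eps_j}(u_j)-\tfrac1p|u_j|^p\big)I-\eps_j^2\nabla_gu_j\otimes\nabla_gu_j
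\]
is divergence free on $M$. Multiplying it by $N_p\eps_j^{k-n}$ and passing to the limit, we get
\begin{equation}\label{eq:limit}
\int_M\langle I-Q,\nabla X\rangle\,d\mu=0\qquad\text{for every }\mathcal{C}^1\text{ vector field }X .
\end{equation}
In a chart, \eqref{eq:limit} says that $\dv((I-Q)\mu)$ is a measure bounded by $C\mu$. Moreover $I-Q$ has rank at least $k$, so the result quoted above applies. It shows, first, that $\mu\ll\HH^k$. Second, by the Besicovitch--Federer theorem \cite[Theorem 18.1]{mat}, the purely unrectifiable part of $\Sigma$ has zero integral-geometric measure. So this part is $\mu$-null, and by Step 1 it is $\HH^k$-null. This proves (a).

\textbf{Step 3}: The tension. At $\mu$-a.e. $x$, the blow-ups of $(I-Q)\mu$ converge to $\rho(x)(I-Q(x))\HH^k|_{T_x\Sigma}$, and by \eqref{eq:limit} this measure is divergence free. Hence $I-Q(x)$ vanishes on $(T_x\Sigma)^\perp$. Being symmetric, $Q(x)$ preserves $T_x\Sigma$. Its restriction $B(x)$ to $T_x\Sigma$ satisfies
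\[
\tr B=\tr Q-(n-k)\leq N_p-n+k=k-\theta ,
\]
and \eqref{eq:limit} becomes \eqref{eq:equil}.
\end{proof}

\section{A concentration set which is not minimal}\label{sec:example}

Set $d:=n-k$, so that $p<2_d^*$. Let $U$ be the positive radial solution of $-\Delta U+U=U^{p-1}$ in $H^1(\R^d)$, and let $\mathcal{L}:=-\Delta+1-(p-1)U^{p-2}$. The operator $\mathcal{L}$ has exactly one negative eigenvalue $-\omega$, which is simple and has a radial eigenfunction $\Psi$. Its kernel is spanned by the functions $\partial_iU$; see \cite[Proposition 3.1]{msy}. The functions $U$ and $\Psi$ and their first and second derivatives are $O(\exp(-|z|/2))$.

Let $\mathbb{T}:=\R/2\pi\mathbb{Z}$ and write the points of $\mathbb{T}^n$ as $(x,s,y)\in\mathbb{T}^d\times\mathbb{T}\times\mathbb{T}^{k-1}$. For $\vartheta\in(0,1)$, to be fixed later, we define
\[
\beta:=\omega\exp(\sin x_1),\qquad\varrho:=\exp(-\vartheta\sin x_1),
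\]
\[
g:=|dx|^2+\beta^{-1}ds^2+(\varrho^2\beta)^{\frac1{k-1}}|dy|^2 .
\]
The volume density is $\varrho$. The torus $\{x\}\times\mathbb{T}^k$ has mean curvature vector $-\nabla\log\varrho$, which does not vanish if $|x_1|\leq1$.

Let $\eps=1/j$ with $j\in\mathbb{N}$, and let $|\xi|\leq1$. We look for a solution $u=v(z,\tau)$, where
\[
z:=\frac{x-(\xi,0,\dots,0)}\eps,\qquad\tau:=\frac s\eps,
\]
and $v$ is defined on $D_j:=(\R/2\pi j\mathbb{Z})^d\times\mathbb{T}$. We represent $z$ in the cube $[-\pi j,\pi j]^d$. All functions are taken to be even in each of $z_2,\dots,z_d,\tau$. We must solve $Lv=v_+^{p-1}$, where
\[
Lv:=-\varrho^{-1}\dv_z(\varrho\nabla_zv)-\beta v_{\tau\tau}+v
\]
and the coefficients are evaluated at $x_1=\xi+\eps z_1$.

Fix a smooth cut-off function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
\[
\tilde U:=\chi(\eps|z|)U,\qquad Y_1:=\chi(\eps|z|)\partial_1U,\qquad Y_2:=\chi(\eps|z|)\Psi\cos\tau .
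\]
In this section $o(1)$ refers to $j\to\infty$. These terms, and the constants $C$, are uniform in all the parameters, including $\vartheta$.

\begin{lemma}\label{lem:linear}
There is $\xi_0\in(0,1)$, independent of $\vartheta$, such that for $|\xi|\leq\xi_0$, $j$ large and $h\in\mathcal{C}^0(D_j)$, the problem
\[
L\phi-(p-1)\tilde U^{p-2}\phi=h+\lambda_1Y_1+\lambda_2Y_2,\qquad\int_{D_j}\phi Y_1=\int_{D_j}\phi Y_2=0,
\]
has a unique solution $(\phi,\lambda_1,\lambda_2)$. It satisfies $\|\phi\|_\infty+|\lambda_1|+|\lambda_2|\leq C\|h\|_\infty$.
\end{lemma}

\begin{proof}
By the Fredholm alternative it suffices to prove the estimate. If it fails, there is a sequence with $j\to\infty$, $\xi\to0$, $\|h\|_\infty\to0$ and $\|\phi\|_\infty+|\lambda_1|+|\lambda_2|=1$. Along a subsequence the multipliers converge, and $\phi$ converges locally to a bounded solution $\phi_0$ of
\[
\mathcal{L}\phi_0-\omega\,\partial_\tau^2\phi_0=\lambda_1^0\,\partial_1U+\lambda_2^0\,\Psi\cos\tau\qquad\text{on }\R^d\times\mathbb{T}.
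\]
The functions $\partial_1U$ and $\Psi\cos\tau$ are orthogonal, and they solve the homogeneous equation. Testing with them gives $\lambda_1^0=\lambda_2^0=0$.

The $l$-th Fourier coefficient of $\phi_0$ in $\tau$ is then a bounded solution of $(\mathcal{L}+\omega l^2)w=0$, so it decays exponentially. By the properties of $\mathcal{L}$ and by evenness, $\phi_0$ is a linear combination of $\partial_1U$ and $\Psi\cos\tau$. The orthogonality conditions give $\phi_0=0$. Hence $\tilde U^{p-2}\phi\to0$ uniformly. The maximum principle yields $\|\phi\|_\infty\leq\|L\phi\|_\infty\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
Let $\gamma:=\min\{1,p-2\}$. There is $t_0>0$, independent of $\vartheta$, with the following property. For $j$ large, $0\leq t\leq t_0$ and $|\xi|\leq\xi_0$ there exist $v=\tilde U+tY_2+\phi$ and $\lambda_1,\lambda_2$, depending continuously on $(t,\xi)$, such that
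\begin{gather}
Lv-v_+^{p-1}=\lambda_1Y_1+\lambda_2Y_2,\qquad\int_{D_j}\phi Y_1=\int_{D_j}\phi Y_2=0,\label{eq:proj}\\
\|\phi\|_\infty+|\lambda_1|+|\lambda_2-t(\beta(\xi)-\omega)|\leq Ct^{1+\gamma}+o(1).\label{eq:lambda}
\end{gather}
Moreover $|v|+|\nabla v|\leq C\exp(-|z|/4)$, and $\|v-\tilde U\|_{H^1(D_j)}\to0$ as $t\to0$ and $j\to\infty$, uniformly in $\xi$ and $\vartheta$.
\end{lemma}

\begin{proof}
Since $\mathcal{L}\Psi=-\omega\Psi$, we have, in the supremum norm,
\[
L(\tilde U+tY_2)-\tilde U^{p-1}-(p-1)\tilde U^{p-2}\,tY_2=t(\beta(\xi)-\omega)Y_2+o(1).
\]
The multiple of $Y_2$ is absorbed in $\lambda_2$. The remainder
\[
w\mapsto(\tilde U+w)_+^{p-1}-\tilde U^{p-1}-(p-1)\tilde U^{p-2}w
\]
vanishes at $w=0$ and has Lipschitz constant at most $Cr^\gamma$ on $\{\|w\|_\infty\leq r\}$, for $r\leq1$. Lemma \ref{lem:linear} and the contraction principle, in a fixed small ball of $\mathcal{C}^0(D_j)$, give \eqref{eq:proj}, \eqref{eq:lambda} and the continuous dependence.

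If $t_0$ is small and $j$ is large, then $v_+^{p-2}\leq\frac12$ outside a fixed ball $\{|z|\leq R_0\}$. The function
\[
W(z):=\sum_{l\in\mathbb{Z}^d}\exp\Big(-\tfrac14\sqrt{1+|z+2\pi jl|^2}\Big)
\]
satisfies $(L-\frac12)W\geq\frac14W$, and it is comparable to $\exp(-|z|/4)$ on the cube. By comparison, $|v|\leq CW$. Elliptic estimates give the bound on $\nabla v$ and a uniform $\mathcal{C}^{1,1/2}$-bound. The last assertion follows from these bounds and \eqref{eq:lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $v$ be as in Lemma \ref{lem:nonlinear}. Set
\[
\ell:=\tfrac12(|\nabla_zv|^2+\beta v_\tau^2+v^2)-\tfrac1pv_+^p,\qquad
\Pi(t,\xi):=\int_{D_j}\varrho\cos x_1\,\big(\tfrac12\beta v_\tau^2-\vartheta\ell\big).
\]
Multiply \eqref{eq:proj} by $\varrho\,\partial_1v$ and integrate by parts. Since $\beta'=\beta\cos x_1$ and $\varrho'=-\vartheta\varrho\cos x_1$, we obtain
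\begin{equation}\label{eq:poh}
-\eps\,\Pi=\lambda_1\int_{D_j}\varrho\,Y_1\partial_1v+\lambda_2\int_{D_j}\varrho\,Y_2\partial_1v .
\end{equation}
By the decay of $v$,
\begin{equation}\label{eq:Pi}
\Pi=\varrho(\xi)\cos\xi\,\Big(\frac{\beta(\xi)}2\int_{D_j}v_\tau^2-\vartheta\int_{D_j}\ell\Big)+o(1).
\end{equation}

Put $\ell_0:=2\pi N_p^{-1}\int_{\R^d}U^p>0$. By Lemma \ref{lem:nonlinear} we may decrease $t_0$ so that, for large $j$,
\[
\tfrac12\ell_0\leq\int_{D_j}\ell\leq2\ell_0,\qquad\int_{D_j}\varrho\,Y_1\partial_1v>0,\qquad v(0,\cdot)\geq\tfrac12U(0).
\]
We also require that $Ct_0^\gamma<\frac12|\beta(\pm\xi_0)-\omega|$, where $C$ is the constant in \eqref{eq:lambda}.

We have $\int vY_2=t\int Y_2^2$. Integrating by parts in $\tau$ and using the Cauchy--Schwarz inequality, we get $\int v_\tau^2\geq t^2\int Y_2^2\geq ct^2$. In view of \eqref{eq:Pi}, we can now fix $\vartheta$ so small that $\Pi(t_0,\cdot)>0$ for large $j$. Next, $\int v_\tau^2\to0$ as $t\to0$ and $j\to\infty$. So we can fix $t_1\in(0,t_0)$ such that $\Pi(t_1,\cdot)<0$ for large $j$. Finally, by \eqref{eq:lambda}, for large $j$ we have
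\[
\lambda_2(t,-\xi_0)<0<\lambda_2(t,\xi_0)\qquad\text{for all }t\in[t_1,t_0].
\]
By the Poincar\'e--Miranda theorem, $\Pi$ and $\lambda_2$ have a common zero $(t_j,\xi_j)$ in $[t_1,t_0]\times[-\xi_0,\xi_0]$. At this point \eqref{eq:poh} gives $\lambda_1=0$. So $Lv=v_+^{p-1}$, and $v>0$ by the maximum principle.

The corresponding function $u_j$ solves $(\wp_{1/j})$. By the decay of $v$, its energy is at most $Cj^{-d}$. Pass to a subsequence such that $\xi_j\to\xi_*$. The decay of $v$ and the bound $v(0,\cdot)\geq\frac12U(0)$ show that the concentration set is $\{(\xi_*,0,\dots,0)\}\times\mathbb{T}^k$. Its mean curvature has length $\vartheta\cos\xi_*>0$.
\end{proof}

\appendix

\section{An inequality for matrix-valued measures}\label{sec:app}

Here we prove Proposition \ref{prop:ms}. Constants depend only on $\mathcal{K}$. We write $\bar\sigma\in\mathcal{K}$ for the $\mu$-average of $\sigma$, and $\Var(\mu):=\int|\sigma-\bar\sigma|^2d\mu$.

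The first lemma is a quantitative form of the projection argument of \cite{adhr}, which goes back to Allard's strong constancy lemma \cite{all}.

\begin{lemma}\label{lem:base}
Let $\mu=\sum_i\mu_i$ be a finite sum of nonzero positive measures, with $\mu_i$ concentrated on $\overline{B}(x_i,r_i)$ and $\sum_ir_i^k\leq H$. Let $\sigma_i$ be the $\mu_i$-average of $\sigma$. Then
\[
\|\mu\|\leq C_0\Big(H^{1/k}\|\dv S\|+\|S-\sigma\mu\|+\sum_i\|\mu_i\|\,|\sigma_i-\bar\sigma|^2\Big).
\]
\end{lemma}

\begin{proof}
The $k$-th singular value is bounded below on $\mathcal{K}$. So there are $k\times n$ matrices $P$, with orthonormal rows, and $W$, with $|W|\leq C$, such that $W\bar\sigma P^t=I_k$. Push forward by $P:\R^n\to\R^k$, and set $\gamma:=P_\#\mu$, $y_i:=Px_i$ and $b_i:=P_\#(W(\sigma-\sigma_i)P^t\mu_i)$. Then
\[
P_\#(WSP^t)=\gamma I_k+G+\sum_ib_i,\qquad\|G\|\leq C\|S-\sigma\mu\|+C\sum_i\|\mu_i\|\,|\sigma_i-\bar\sigma| .
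\]
The divergence of the left-hand side is $f:=P_\#(W\dv S)$. Thus
\[
\nabla\gamma=f-\dv G-\sum_i\dv b_i .
\]
After mollifying at a scale smaller than $\min r_i$, we may assume that all these measures are smooth functions. Then $\gamma$ vanishes outside $\bigcup B(y_i,2r_i)$. Each $b_i$ is supported in $B(y_i,2r_i)$, has integral zero, and satisfies $\|b_i\|\leq C\|\mu_i\|$.

Let $L\geq4$ and $F:=\bigcup B(y_i,Lr_i)$. Tile $\R^k$ by cubes $Q$ of side $s:=CLH^{1/k}$, with $C$ so large that $|F|\leq\frac12|Q|$. Let $\kappa$ be the rescaling to size $s$ of a fixed smooth radial probability density which is supported in $B_{2\sqrt k}$ and positive on $\overline{B}_{\sqrt k}$. Let $\Gamma$ be the fundamental solution of $\Delta$ on $\R^k$, and set $X:=\nabla\Gamma-\nabla\Gamma*\kappa$. Then $\dv X=\delta_0-\kappa$. By Newton's theorem, $X$ vanishes outside $B_{2\sqrt k\,s}$. Moreover $\|X\|_{L^1}\leq Cs$ and $|\nabla^2X(z)|\leq C|z|^{-k-1}$.

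Writing $\mathcal{T}G:=\sum_{a,b}X_a*\partial_bG_{ab}$, we have
\begin{equation}\label{eq:repr}
\gamma-\kappa*\gamma=\sum_aX_a*f_a-\mathcal{T}G-\sum_i\mathcal{T}b_i .
\end{equation}
The operator $\mathcal{T}$ consists of second order Riesz transforms applied to $G-\kappa*G$. So it is of weak type $(1,1)$, uniformly in $s$ \cite[Chapter II]{st}. Its values on $Q$ depend only on the values of $G$ on the $3\sqrt k\,s$-neighborhood $Q^*$ of $Q$. Since $b_i$ has integral zero, the bound on $\nabla^2X$ gives $\int_{\R^k\setminus F}|\mathcal{T}b_i|\leq C\|b_i\|/L$. Hence $\Xi:=|\sum_aX_a*f_a|+\sum_i|\mathcal{T}b_i|$ satisfies
\[
\int_{\R^k\setminus F}\Xi\leq Cs\|f\|+\frac CL\|\mu\| .
\]

On $Q\setminus F$ we have $\gamma=0$, so \eqref{eq:repr} gives
\[
\frac c{|Q|}\int_Q\gamma\leq\kappa*\gamma\leq|\mathcal{T}G|+\Xi .
\]
One of the last two functions is therefore at least $\frac c{2|Q|}\int_Q\gamma$ on a subset of $Q\setminus F$ of measure at least $|Q|/4$. By the weak type estimate or by Chebyshev's inequality,
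\[
\int_Q\gamma\leq C\int_{Q^*}|G|+C\int_{Q\setminus F}\Xi .
\]
Summing over $Q$, we get $\|\mu\|\leq C(\|G\|+LH^{1/k}\|\dv S\|+L^{-1}\|\mu\|)$. Fix $L$ large and absorb the last term. To finish, use $C|\sigma_i-\bar\sigma|\leq\frac12+\frac12C^2|\sigma_i-\bar\sigma|^2$ and absorb again.
\end{proof}

\begin{lemma}\label{lem:partition}
Let $E\neq\emptyset$ be compact, $h>\HH^k_\infty(E)$ and $0<\delta\leq\frac12$. There are finitely many Lipschitz functions $\chi_i\geq0$, supported in balls $\overline{B}(x_i,6r_i)$, such that $\sum\chi_i\leq1$, with equality on $E$, such that $\sum r_i^k\leq2\delta^{-k}h$, and such that
\[
\sum_i\HH^k_\infty(E\cap\spt\chi_i)^{1/k}\,\|\dv(\chi_iS)\|\leq h^{1/k}\|\dv S\|+C\delta\|S\| .
\]
\end{lemma}

\begin{proof}
Cover $E$ by finitely many balls $B(z_l,\rho_l)$ with $\sum\rho_l^k\leq h$. Define
\[
\nu:=\sum_l\rho_l^k\delta_{z_l}+h\frac{|S|}{\|S\|},
\]
omitting the last term if $S=0$. For $x\in E$, let $r(x)$ be the largest $r$ such that $\nu(\overline{B}(x,r))\geq(\delta r)^k$. Then $\min_l\rho_l\leq r(x)\leq(2h)^{1/k}/\delta$.

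By Vitali's lemma there are finitely many disjoint balls $\overline{B}(x_i,r_i)$, with $r_i=r(x_i)$ and $r_1\geq r_2\geq\cdots$, such that the balls $\overline{B}(x_i,5r_i)$ cover $E$. We have $\sum(\delta r_i)^k\leq\|\nu\|\leq2h$. By maximality, $\nu(\overline{B}(x_i,r))<(\delta r)^k$ for $r>r_i$. In particular,
\begin{equation}\label{eq:doubling}
\sum_i|S|(\overline{B}(x_i,6r_i))\leq\frac{\|S\|}h\sum_i(6\delta r_i)^k\leq2\cdot6^k\|S\| .
\end{equation}

Suppose that $B(z_l,\rho_l)$ meets $\overline{B}(x_i,6r_i)$. If $\rho_l>6r_i$, then $\nu(\overline{B}(x_i,2\rho_l))\geq\rho_l^k\geq(2\delta\rho_l)^k$, which contradicts the maximality of $r_i$. So $\rho_l\leq6r_i$ and $z_l\in\overline{B}(x_i,12r_i)$. Hence
\begin{equation}\label{eq:content}
\HH^k_\infty(E\cap\overline{B}(x_i,6r_i))\leq\min\{h,(12\delta r_i)^k\}.
\end{equation}

Set $\psi_0:=0$, $\psi_i:=\min\{1,(6-|x-x_i|/r_i)_+\}$ and $\chi_i:=\max_{l\leq i}\psi_l-\max_{l<i}\psi_l$. Then $\chi_i$ is supported in $\overline{B}(x_i,6r_i)$. Since the radii are nonincreasing, its Lipschitz constant is at most $2/r_i$. Mollifying $\chi_i$, we see that
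\[
\|\dv(\chi_iS)\|\leq\int\chi_i\,d|\dv S|+\frac2{r_i}|S|(\overline{B}(x_i,6r_i)).
\]
The claim follows from \eqref{eq:doubling} and \eqref{eq:content}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ms}]
By inner regularity we may assume that $E$ is compact. Set $\mathcal{R}:=\HH^k_\infty(E)^{1/k}\|\dv S\|+\|S-\sigma\mu\|$. We claim that for each $j\geq0$ there is a constant $A_j$ such that
\begin{equation}\label{eq:induction}
\frac j2\|\mu\|\leq C_0\Var(\mu)+A_j\mathcal{R}
\end{equation}
for all admissible $E,\mu,\sigma,S$. Since $\Var(\mu)\leq(\operatorname{diam}\mathcal{K})^2\|\mu\|$, the proposition then follows by taking $j$ large.

The case $j=0$ is trivial. Assume \eqref{eq:induction} for some $j$. Take $\chi_i$ from Lemma \ref{lem:partition} and put $\mu_i:=\chi_i\mu$, discarding the zero pieces. Apply \eqref{eq:induction} to $E\cap\spt\chi_i$, $\mu_i$, $\sigma$, $\chi_iS$, and sum over $i$. Add to this the inequality of Lemma \ref{lem:base}, with $H=2\cdot6^k\delta^{-k}h$. Now
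\[
\Var(\mu)=\sum_i\Var(\mu_i)+\sum_i\|\mu_i\|\,|\sigma_i-\bar\sigma|^2 .
\]
Using this identity and letting $h\to\HH^k_\infty(E)$, we obtain
\[
\Big(\frac j2+1\Big)\|\mu\|\leq C_0\Var(\mu)+\Big(A_j+\frac C\delta\Big)\mathcal{R}+CA_j\delta\|S\| .
\]
Finally, $\|S\|\leq C\|\mu\|+\mathcal{R}$. If $\delta$ is chosen small in terms of $A_j$, the last term is at most $\frac12\|\mu\|+\mathcal{R}$. This gives \eqref{eq:induction} for $j+1$.
\end{proof}

\end{document}
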